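\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathscr H}
\newcommand{\LL}{\mathscr L}
\newcommand{\RR}{\mathscr R}
\newcommand{\EE}{\mathscr E}
\newcommand{\JJ}{\mathscr J}
\newcommand{\eps}{\varepsilon}
\newcommand{\aff}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent\textbf{#1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}

\begin{document}

\title{Integral Menger curvature in higher dimensions:\\ circumspheres and L\'eger's integrand}
\author{Claude}
\date{Autonomous unpublished manuscript}
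\maketitle

\begin{abstract}
We prove that a set of finite $m$-dimensional Hausdorff measure in $\R^n$ is rectifiable if either of the two direct generalizations of total Menger curvature is finite. The first is the integral of $R^{-m(m+1)}$, where $R$ is the radius of the sphere through $m+2$ points. The second was proposed by L\'eger in 1999, who stated the result without proof; his method was later found not to yield it. Both theorems rest on an effect that is absent for curves: thin simplices make these integrals depend \emph{linearly} on the distance of the set from a plane or sphere, whatever the exponent.

We also identify the sets on which the two energies are $\sigma$-finite. They are the sets covered, up to measure zero, by countably many $C^1$-graphs of Besov class $B^1_{1,1}$. Finally, we determine for every $q>0$ the closed Lipschitz manifolds on which $R^{-q}$ is integrable. For $q\ge m(m+1)+1$ the only connected ones are round spheres.
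\end{abstract}

\tableofcontents

\section{Introduction}

Three non-collinear points $x,y,z\in\R^n$ lie on a unique circle. Its radius $R$ satisfies
\begin{equation}\label{sine}
\frac1{R(x,y,z)}=\frac{2\dist(x,\aff{y,z})}{|x-y|\,|x-z|},
\end{equation}
where $\aff{\,\cdot\,}$ denotes the affine hull. This number is the \emph{Menger curvature} of the triple. The following theorem of G.~David and J.C.~L\'eger \cite{leger} is the geometric step in the solution of Vitushkin's conjecture for sets of finite length.

\medskip\noindent
\emph{If $E\subset\R^n$ is a Borel set with $\HH^1(E)<\infty$, and if $R^{-2}$ is integrable over $E\times E\times E$, then $E$ is $1$-rectifiable.}
\medskip

Each side of \eqref{sine} has an evident counterpart for a simplex $T=(x,y_0,\dots,y_m)$ with $m+2$ vertices. Let $R(T)$ be the radius of the $m$-sphere through the vertices, with $R(T)=\infty$ if they lie in an $m$-plane. For a measure $\mu$ on $\R^n$ the two sides of \eqref{sine} lead to
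\begin{align}
\RR_q(\mu)&:=\int\frac{d\mu^{m+2}(T)}{R(T)^q},\label{defR}\\
\LL(\mu)&:=\int\left(\frac{\dist(x,\aff{y_0,\dots,y_m})}{|x-y_0|\cdots|x-y_m|}\right)^{m+1}d\mu^{m+2}(T).\label{defL}
\end{align}
We write $\RR_q(E)$ and $\LL(E)$ if $\mu$ is the restriction of $\HH^m$ to $E$. Put
\[
q_0:=m(m+1).
\]
Both $\RR_{q_0}(E)$ and $\LL(E)$ scale like $\HH^m(E)$. For $m=1$ both are multiples of the total Menger curvature.

For $m\ge2$ both energies have been set aside. L\'eger introduced $\LL$ and stated as Theorem~0.3 of \cite{leger} that its finiteness implies rectifiability, leaving the adaptation of his proof to the reader. G.~Lerman and J.T.~Whitehouse \cite[Section 6.3]{LW2} found that the adaptation controls only the $(m+1)$-st powers of P.~Jones' $\beta$-numbers, whereas the argument needs their squares. M.~Meurer \cite{meurer} came to the same conclusion. To our knowledge, no proof of L\'eger's statement has appeared.

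P.~Strzelecki and H.~von der Mosel \cite{SvdM} examined both candidates for surfaces in $\R^3$. They regarded $\RR_q$ as the most natural one, but observed that $1/R$ can be unbounded on smooth surfaces. They also showed that high powers of integrands like L\'eger's are not even integrable on the round sphere. They therefore passed to a tamer integrand, comparable to the least height of $T$ divided by $(\diam T)^2$. The later theory uses integrands of this tame kind. It includes regularity and energy spaces \cite{kol1,BK}, uniform rectifiability \cite{LW1,LW2}, and rectifiability of first and higher order \cite{meurer,kol2}. In particular, Meurer proved an analogue of L\'eger's theorem for integrands that are \emph{quadratic} in the height of $T$. This matches the characterization of rectifiability by square summable $\beta$-numbers due to J.~Azzam and X.~Tolsa \cite{tolsa,AT}.

The exponents $q_0$ and $m+1$ exceed $2$, so none of these results answers the original question.

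\begin{quote}
\emph{Do the energies \eqref{defR} and \eqref{defL} detect rectifiability? If so, what exactly do they measure?}
\end{quote}

We answer both parts. From now on $2\le m<n$.

\begin{theorem}[Rectifiability]\label{T1}
Let $E\subset\R^n$ be a Borel set with $\HH^m(E)<\infty$. If $\LL(E)<\infty$ or $\RR_{q_0}(E)<\infty$, then $E$ is $m$-rectifiable.
\end{theorem}

The exponent $q_0$ is sharp. Indeed, $1/R\le2/\diam T$, so for $q<q_0$ the energy $\RR_q$ is finite on every compact Ahlfors regular set, rectifiable or not. Section~\ref{S5} contains a quantitative version of the theorem, and a version for measures whose curvature is only finite pointwise.

The proof turns the defect noticed in \cite{SvdM} into a tool. Suppose that a piece of $E$ of unit size deviates from a plane by a small amount $\beta$. A typical simplex then contributes $\beta^{m+1}$ to $\LL$, which is too little. But with probability about $\beta$, the points $y_0,\dots,y_m$ lie within distance $\beta$ of an $(m-1)$-plane. The plane that they span is then tilted by an angle of order one. These \emph{thin} simplices contribute $\beta$, which is more than the $\beta^2$ one needs. The main work is to prove this for a set that may have holes at all scales (Theorem~\ref{thin}).

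The resulting estimate is two-sided. Let
\begin{equation}\label{beta}
\beta(x,r):=\min_P\frac1{r^{m}}\int_{B(x,r)}\frac{\dist(y,P)}r\,d\mu(y),\qquad
\JJ_s(\mu):=\int\!\!\int_0^\infty\frac{\beta(x,r)}{r^s}\,\frac{dr}r\,d\mu(x),
\end{equation}
where $P$ runs over all affine $m$-planes. Note that $\JJ_s$ involves the first power of $\beta$.

\begin{theorem}[Energy and $\beta$-numbers]\label{T2}
Let $\diam\spt\mu=1$, and assume that $C_0^{-1}r^m\le\mu(B(x,r))\le C_0r^m$ for $x\in\spt\mu$ and $0<r\le1$. Then for $0\le s<1$
\[
C^{-1}\JJ_0(\mu)\le\LL(\mu)\le C\JJ_0(\mu),\qquad
C^{-1}\RR_{q_0+s}(\mu)\le\JJ_s(\mu)\le C\bigl(\RR_{q_0+s}(\mu)+1\bigr),
\]
with $C=C(m,n,s,C_0)$.
\end{theorem}

For $0\le s<1$ the Besov space $B^{1+s}_{1,1}$ consists of those $g\in L^1(\R^m,\R^{n-m})$ for which
\begin{equation}\label{besov}
[g]_s:=\int_{\R^m}\int_{\R^m}\frac{|g(u+h)+g(u-h)-2g(u)|}{|h|^{m+1+s}}\,dh\,du<\infty .
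\end{equation}
It describes the sets of finite energy without any assumption on their density.

\begin{theorem}[Sets of $\sigma$-finite energy]\label{T3}
Let $E\subset\R^n$ be a Borel set with $\HH^m(E)<\infty$, and let $0\le s<1$. The following are equivalent.
\begin{enumerate}
\item[\rm(i)] $E$ is a countable union of Borel sets on which $\RR_{q_0+s}$ is finite.
\item[\rm(ii)] $\HH^m$-almost all of $E$ is covered by countably many rotated graphs of functions in $C^1\cap B^{1+s}_{1,1}$.
\end{enumerate}
For $s=0$ the same holds with $\LL$ in place of $\RR_{q_0}$.
\end{theorem}

For $m=1$, $\sigma$-finiteness of total Menger curvature is equivalent to rectifiability \cite[Theorem 0.2]{leger}. In higher dimensions it is strictly stronger.

\begin{corollary}[Failure of the converse]\label{C4}
Some $C^1$-graph contains a compact set $E$ with $\HH^m(E)>0$ such that $\LL(E')=\RR_{q_0}(E')=\infty$ for all Borel sets $E'\subset E$ with $\HH^m(E')>0$.
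\end{corollary}

For manifolds we can treat all exponents. By a Lipschitz submanifold we mean a set that is locally the graph of a Lipschitz function.

\begin{theorem}[Energy spaces and rigidity]\label{T5}
Let $\Sigma\subset\R^n$ be a compact, connected $m$-dimensional Lipschitz submanifold without boundary.
\begin{enumerate}
\item[\rm(i)] If $0<q<q_0$, then $\RR_q(\Sigma)<\infty$.
\item[\rm(ii)] If $q_0\le q<q_0+1$, then $\RR_q(\Sigma)<\infty$ if and only if the graph functions of $\Sigma$ are locally of class $B^{1+q-q_0}_{1,1}$.
\item[\rm(iii)] If $q\ge q_0+1$, then $\RR_q(\Sigma)<\infty$ if and only if $\Sigma$ is a round sphere.
\end{enumerate}
\end{theorem}

Thus for surfaces the circumsphere energy has a nontrivial regularity theory exactly for $6\le q<7$. In the range $q\ge8$ considered in \cite{SvdM}, only round spheres have finite energy. For the tame integrands, S.~Blatt and S.~Kolasi\'nski \cite{BK} found energy spaces whose integrability exponent is that of the energy. Here it always equals $1$.

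\begin{remark}\label{R1}
Our lower bounds hold for the integrand $\dist(x,\aff{y_0,\dots,y_m})^p(\diam T)^{-p-q_0}$ with \emph{any} $p>1$. They therefore apply to the family of integrands $\dist(x,\aff{y_0,y_1,y_2})^pM^{-\alpha p}$ on surfaces from \cite[Appendix B]{SvdM}, where $M$ is a mean of the distances $|x-y_i|$. If $(\alpha-1)p\ge6$, finite energy implies rectifiability. If $(\alpha-1)p\ge7$, the round sphere has infinite energy, by Proposition~\ref{runs}(i) and because $\beta(x,r)\approx r$ on the sphere. This was shown in \cite{SvdM} for $(\alpha-1)p\ge12$, following a suggestion of K.~Oleszkiewicz. That example is the origin of our use of tilted planes.
\end{remark}

\begin{remark}
Let $\mu$ be Ahlfors regular. Suppose that $\LL(\mu|_{B})\le Cr^m$ for all balls $B$ of radius $r$, or that the same holds for $\RR_{q_0}$. Proposition~\ref{runs}, applied to rescaled restrictions of $\mu$, shows that $\beta\,d\mu\,dr/r$ is a Carleson measure. Hence so is $\beta^2\,d\mu\,dr/r$, and $\mu$ is uniformly rectifiable by the theorem of David and S.~Semmes \cite[Theorem I.1.57]{DS}.
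\end{remark}

\section{Notation. The energies}

\subsection{Basic notation}

Balls $B(x,r)$ are closed, $U_t(L):=\{y:\dist(y,L)\le t\}$, and $r_k:=2^{-k}$. A \emph{plane} is an affine $m$-plane unless another dimension is indicated. We write $\pi_L$ for the orthogonal projection onto $L$. The angle $\angle(L,L')$ is the norm of the difference of the linear parts of $\pi_L$ and $\pi_{L'}$. In Sections 2--7 a \emph{sphere} $S$ is a round $m$-sphere or a plane, and $\kappa(S)$ is its inverse radius. We write $a\lesssim b$ if $a\le Cb$. The constants $C,c>0$ may depend on $m,n,p,s$ and on the parameters named in the statement at hand.

\smallskip\noindent\textbf{Simplices.}
Put $V(y_0,\dots,y_j):=|(y_1-y_0)\wedge\dots\wedge(y_j-y_0)|$, with $V(y_0):=1$. This function is symmetric, and it is the product of the distances $\dist(y_i,\aff{y_0,\dots,y_{i-1}})$. Let $P$ be a plane through $0$. Replacing vectors one at a time by their projections onto $P$, we get
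\begin{equation}\label{wedge}
|y_0\wedge\dots\wedge y_m|\le|y_0|\cdots|y_m|\sum_i\frac{\dist(y_i,P)}{|y_i|}.
\end{equation}
Hence, for $T=(x_0,\dots,x_{m+1})$ and any plane $P$,
\begin{equation}\label{Vflat}
V(T)\lesssim(\diam T)^m\sum_i\dist(x_i,P).
\end{equation}
We shall often use the following fact, which holds because the barycentric coordinates involved are bounded.

\begin{itemize}
\item[(F)] Let $y=(y_0,\dots,y_j)$ be bounded, with $V(y)\ge c$, and let all $y_i$ lie in $U_\eps(L)$ for an affine subspace $L$. Then bounded parts of $\aff y$ lie in $U_{C\eps}(L)$. If $\dim L=j$, then also $\angle(L,\aff y)\lesssim\eps$, and $|\dist(\cdot,L)-\dist(\cdot,\aff y)|\lesssim\eps$ on bounded sets.
\end{itemize}

\noindent\textbf{Lifts.}
Let $\hat z:=(z,|z|^2)\in\R^{n+1}$. For $T=(x_0,\dots,x_{m+1})$ put $z_i:=x_i-x_0$ and
\[
W(T):=|\hat z_1\wedge\dots\wedge\hat z_{m+1}|,\qquad\kappa(T):=1/R(T).
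\]
If $V(T)>0$ and $x_0+a$ is the circumcentre, then $|z_i|^2=2a\cdot z_i$. Thus the $\hat z_i$ span the graph of $z\mapsto2a\cdot z$, and
\begin{equation}\label{WV}
W(T)=V(T)\sqrt{1+4R(T)^2}.
\end{equation}
In particular, $W$ is symmetric. If $T$ lies on a sphere $S$ and $W(T)>0$, then $\kappa(T)=\kappa(S)$.

\subsection{Admissible measures and the energies}

We call a compactly supported Borel measure $\mu$ \emph{admissible} if $\mu(B(x,r))\le r^m$ for all $x$ and $r$. Then $\beta\le1$, and
\[
\beta(x,r)\le(r'/r)^{m+1}\beta(x',r')\qquad\text{if }B(x,r)\subset B(x',r').
\]
For $T=(x,y_0,\dots,y_m)$ let
\[
h(T):=\dist(x,\aff{y_0,\dots,y_m}),\qquad\omega_h:=\frac{h}{\diam T},\qquad\omega_\kappa:=\kappa\,\diam T .
\]
Both $\omega_h$ and $\omega_\kappa$ are scale invariant and at most $2$. For $\omega\in\{\omega_h,\omega_\kappa\}$, $p>1$ and $s\ge0$ define
\[
\EE_{p,s}(\mu):=\int\frac{\omega(T)^p}{(\diam T)^{q_0+s}}\,d\mu^{m+2},\qquad
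I(x,r):=\frac1{r^{m(m+2)}}\int_{B(x,r)^{m+2}}\omega^p\,d\mu^{m+2}.
\]
A superscript $h$ or $\kappa$ specifies $\omega$ when necessary. We have
\begin{equation}\label{special}
\EE^h_{m+1,0}\le\LL,\qquad\EE^\kappa_{q_0+s,s}=\RR_{q_0+s}.
\end{equation}
If $T\in B(x,r_k)^{m+2}$, then $2r_k\ge\diam T$ and $x$ lies within $r_k$ of the first vertex of $T$. So Fubini's theorem gives, for admissible $\mu$,
\begin{equation}\label{fubini}
\int\sum_{k\ge0}r_k^{-s}I(x,r_k)\,d\mu(x)\lesssim\EE_{p,s}(\mu).
\end{equation}
For $\mu$ as in Theorem~\ref{T2} the reverse inequality holds too. Indeed, every $T$ then lies in $B(x,r_k)^{m+2}$, for some $r_k\approx\diam T$ and for a set of points $x$ of measure $\gtrsim r_k^m$.

\subsection{Two simple estimates}

Covering by balls of radius $\tau\rho$ shows that, for admissible $\mu$ and every $j$-plane $L$ with $j<m$,
\begin{equation}\label{tube}
\mu\bigl(U_{\tau\rho}(L)\cap B(x,\rho)\bigr)\lesssim\tau^{m-j}\rho^m .
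\end{equation}
We combine this with the following \emph{product rule}. Suppose that $l$ points are chosen successively according to measures of bounded mass, and that $\xi_i\ge0$ depends on the first $i$ points. Suppose also that, whatever the earlier points are, the $i$-th points with $\xi_i\le\tau$ have measure $\lesssim\tau^{a_i}$, where $a_i>1$ for $i<l$ and $a_l\ge1$. Then $\xi:=\xi_1\cdots\xi_l$ satisfies
\begin{equation}\label{product}
\operatorname{meas}\{\xi\le t\}\lesssim t,\qquad\text{and hence}\qquad\int\min(1,a/\xi)^p\lesssim a\quad\text{for }a\ge0,\ p>1 .
\end{equation}
Indeed, integration in the last point gives $Ct/(\xi_1\cdots\xi_{l-1})$, and the earlier integrals of the $1/\xi_i$ are bounded.

\begin{lemma}[Degenerate simplices]\label{degenerate}
Let $\mu$ be admissible and $x_0\in B:=B(0,1)$. Then
\[
\mu^m\{y\in B^m:V(x_0,y)\le t\}\lesssim t,\qquad\mu^{m+1}\{y\in B^{m+1}:W(x_0,y)\le t\}\lesssim t .
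\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{tube} and \eqref{product}. For the second, move $x_0$ to the origin. Then $W$ is the product of the distances $\dist(\hat y_{k+1},\Pi_k)$, $0\le k\le m$, where $\Pi_k=\operatorname{span}(\hat y_1,\dots,\hat y_k)$. We estimate the measure of those $y\in B(0,2)$ with $\dist(\hat y,\Pi_k)\le t$, for small $t$. For $k=0$ it is at most $t^m$.

For $k\ge1$ there are a $k$-dimensional subspace $L\subset\R^n$ and $(a,b)\in\R\times L$, with $a^2+|b|^2=1$, such that $\Pi_k\subset\{(u,\tau)\in L\times\R:a\tau+b\cdot u=0\}$. So $y$ lies within $t$ of the set
\[
\{u\in L\cap B(0,3):\ \bigl|a|u|^2+b\cdot u\bigr|\le Ct\}.
\]
This set and its $t$-neighbourhood in $L$ have $k$-volume $\lesssim t$ if $k\ge2$, and $\lesssim\sqrt t$ if $k=1$. Indeed, if $|b|\ge10|a|$, then the derivative of $a|u|^2+b\cdot u$ in the direction of $b$ is bounded below. Otherwise $|u-u_0|^2$ is confined to an interval of length $Ct$, for some bounded $u_0$.

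Covering by balls of radius $2t$, we obtain measure $\lesssim t^{m+1-k}$ for $k\ge2$, and $\lesssim t^{m-1/2}$ for $k=1$. As $m\ge2$, the product rule applies.
\end{proof}

\begin{lemma}[Comparison of spheres]\label{compare}
Let $\mu$ be admissible and $A\subset B(0,1)$ with $\mu(A)\ge\delta$. For spheres $S,S'$ put $\eps:=\int_A(\dist(y,S)+\dist(y,S'))\,d\mu$. Then:
\begin{enumerate}
\item[\rm(i)] $\dist(y,S')\lesssim\dist(y,S)+\eps$ for $y\in B(0,1)$.
\item[\rm(ii)] If $\eps\le\eps_0(\delta)$, then $\kappa(S)\lesssim1$ and $|\kappa(S)-\kappa(S')|\lesssim\eps$.
\item[\rm(iii)] If $S,S'$ are planes, then $\angle(S,S')\lesssim\eps$ and $\dist(y,S')\le\dist(y,S)+C\eps$ for $y\in B(0,1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\eps\le\eps_0$, since otherwise (i) and (iii) are trivial. By Lemma~\ref{degenerate} and Chebyshev's inequality there is $T=(x_0,\dots,x_{m+1})\in A^{m+2}$, with $W(T)\ge c$ and $V(x_0,\dots,x_m)\ge c$, whose vertices lie within $C\eps$ of both spheres. By (F) this gives (iii).

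Move the vertices by at most $C\eps$ to get simplices $T'$ on $S$ and $T''$ on $S'$. Both have $W\ge c/2$, and hence diameter $\gtrsim1$. By \eqref{WV},
\[
\kappa=2t/\sqrt{1-t^2},\qquad\text{where}\quad t=V/W\le(1+(\diam T)^2)^{-1/2}.
\]
So $\kappa$ is bounded and Lipschitz on bounded subsets of $\{W\ge c/2\}$. This proves (ii).

For (i), take $x_0$ as the origin. The lifts of $S$ and $S'$ span $(m+1)$-planes $\hat S$ and $\hat S'$. By (F) in $\R^{n+1}$,
\[
d:=\dist(\hat y,\hat S')\lesssim\dist(y,S)+\eps .
\]
It remains to show that $\dist(y,S')\lesssim d$. If $S'$ is a plane, then $\hat S'=S'\times\R$ and this is clear. Otherwise let $S'$ have centre $a$ and radius $R\gtrsim1$, and let it lie in the $(m+1)$-plane $L$. The point $(u,\tau)\in\hat S'$ nearest to $\hat y$ satisfies $u\in L$, $|u-y|\le d$, and
\[
\bigl||u-a|^2-R^2\bigr|=\bigl||u|^2-\tau\bigr|\lesssim d .
\]
Hence $\dist(u,S')\lesssim d$.
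\end{proof}

\section{From energy bounds to flatness}

The following theorem is the core of the paper. We prove it in Section~\ref{S4}.

\begin{theorem}[Thin simplices]\label{thin}
Let $p>1$ and $\Lambda\ge1$. Let $\nu$ be a measure supported in $\{\Lambda^{-1}\le|y|\le\Lambda\}$, of total mass at least $\Lambda^{-1}$, with $\nu(B(y,r))\le\Lambda r^m$ for all balls. Then there is a plane $P$ with
\[
\int\dist(y,P)\,d\nu(y)\le C(m,n,p,\Lambda)\int\dist(0,\aff{y_0,\dots,y_m})^p\,d\nu^{m+1}.
\]
\end{theorem}

The left side is of first order in the deviation from a plane, although $p$ is arbitrary. The statement is false for $m=1$, as one sees from an arc of a large circle through $0$.

\begin{theorem}[Estimates at one scale]\label{onescale}
Let $\mu$ be admissible, $p>1$, and $B=B(x,r)$. Then $I^h(x,r)+I^\kappa(x,r)\lesssim\beta(x,r)$. If $\mu(B)\ge\delta r^m$, then moreover:
\begin{enumerate}
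\item[\rm(i)] $\beta(x,r)\lesssim I^h(x,r)$.
\item[\rm(ii)] There is a sphere $S$ with
\[
\frac1{r^{m+1}}\int_B\dist(y,S)\,d\mu\lesssim I^\kappa(x,r),\qquad r\kappa(S)\lesssim I^\kappa(x,r)^{1/p}\lesssim1 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $B=B(0,1)$. Let $P$ be optimal for $\beta$, and let $d_i$ be the distances from $P$ of the vertices of $T=(x,y)\in B^{m+2}$. Use $h=V(T)/V(y)$, \eqref{Vflat}, \eqref{WV} and $\diam T\le2R(T)$. This gives
\[
\omega_h\lesssim\sum_i\min\Bigl(1,\frac{d_i}{V(y)}\Bigr),\qquad\omega_\kappa\lesssim\sum_i\min\Bigl(1,\frac{d_i}{W(T)}\Bigr).
\]
In the $i$-th term fix the $i$-th vertex and integrate the $p$-th power over the others. By Lemma~\ref{degenerate}, the symmetry of $V$ and $W$, and \eqref{product}, the result is $\lesssim d_i$. This proves the first assertion.

For (i) and (ii) we may assume that $I$ is small, since otherwise any plane through $0$ will do. Fix $\eta>0$ with $(2\eta)^m<\delta/2$. The points $o\in B$ with
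\[
\int_{B^{m+1}}\omega(o,y)^p\,d\mu^{m+1}(y)\le2I/\delta
\]
have measure at least $\delta/2$. So two of them, $o_1$ and $o_2$, satisfy $|o_1-o_2|>2\eta$. Let $\nu_i$ be the restriction of $\mu$ to $B\setminus B(o_i,\eta)$. We claim that there are spheres $S_i$, which are planes in case (i), with
\begin{equation}\label{Si}
\int\dist(y,S_i)\,d\nu_i\lesssim I .
\end{equation}
In case (i) this is Theorem~\ref{thin} with the origin at $o_i$.

In case (ii) we use the inversion $y^*:=(y-o_i)/|y-o_i|^2$, which is bi-Lipschitz near $\spt\nu_i$. It maps a sphere of radius $R$ through $o_i$ to a plane at distance $1/(2R)$ from $0$. So for almost all $y$
\[
2\dist(0,\aff{y_0^*,\dots,y_m^*})=\kappa(o_i,y)\le\eta^{-1}\omega_\kappa(o_i,y).
\]
Apply Theorem~\ref{thin} to the image of $\nu_i$, and let $S_i$ be the sphere through $o_i$ that corresponds to the resulting plane $P$. Then $\dist(y,S_i)\lesssim\dist(y^*,P)$ on $\spt\nu_i$, and \eqref{Si} follows.

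The part of $B$ outside both small balls has measure at least $\delta/2$. Lemma~\ref{compare}(i) gives $\dist(y,S_1)\lesssim\dist(y,S_2)+I$ on $B$. Since $B(o_1,\eta)$ misses $B(o_2,\eta)$, we obtain $\int_B\dist(y,S_1)\,d\mu\lesssim I$.

Finally, in case (ii) choose $T\in B^{m+2}$ with $W(T)\ge c$ and $\omega_\kappa(T)^p\lesssim I$, whose vertices lie within $CI$ of $S_1$. As in the proof of Lemma~\ref{compare}(ii), $\kappa(S_1)\le\kappa(T)+CI\lesssim I^{1/p}$.
\end{proof}

We now sum over those scales at which the density has not yet dropped. For $x\in\spt\mu$ let
\[
k_\delta(x):=\sup\{k:\mu(B(x,r_j))\ge\delta r_j^m\text{ for }0\le j\le k\},\qquad
J_{\delta,s}(x):=\sum_{0\le k\le k_\delta(x)}r_k^{-s}\beta(x,r_k).
\]
The sum is empty if $\mu(B(x,1))<\delta$.

\begin{proposition}\label{runs}
Let $\mu$ be admissible with $\diam\spt\mu\le1$, and let $p>1$, $\delta>0$. Then
\begin{enumerate}
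\item[\rm(i)] $\int J_{\delta,s}\,d\mu\lesssim\EE^h_{p,s}(\mu)$ for all $s\ge0$;
\item[\rm(ii)] $\int J_{\delta,s}\,d\mu\lesssim\EE^\kappa_{p,s}(\mu)+\EE^\kappa_{p,s}(\mu)^{1/p}$ for $0\le s<1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (i) follows from Theorem~\ref{onescale}(i) and \eqref{fubini}.

For (ii), fix $x$ and write $I_k:=I^\kappa(x,r_k)$. For $k\le k_\delta(x)$ let $S_k$ be the sphere given by Theorem~\ref{onescale}(ii) for $B(x,r_k)$. If $k+1\le k_\delta(x)$, then
\[
|\kappa(S_{k+1})-\kappa(S_k)|\lesssim(I_k+I_{k+1})/r_k .
\]
If $I_k+I_{k+1}$ is small, this is Lemma~\ref{compare}(ii), rescaled, with $A=B(x,r_{k+1})$. Otherwise it follows from $\kappa(S_j)\lesssim1/r_j$. Next, in $B(x,Cr_k)$ the sphere $S_k$ deviates from one of its tangent planes by $\lesssim\kappa(S_k)r_k^2$. Thus
\begin{equation}\label{kapparec}
\kappa(S_k)\lesssim I_0^{1/p}+\sum_{j\le k}\frac{I_j}{r_j},\qquad\beta(x,r_k)\lesssim I_k+r_k\,\kappa(S_k).
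\end{equation}
Multiply the second inequality by $r_k^{-s}$ and sum over $k$. Since $s<1$, we get
\[
J_{\delta,s}(x)\lesssim I_0^{1/p}+\sum_jr_j^{-s}I_j .
\]
As $I_0\le\EE^\kappa_{p,s}(\mu)$, the claim follows from \eqref{fubini}.
\end{proof}

\section{Thin simplices: Proof of Theorem~\ref{thin}}\label{S4}

We first describe the idea for $m=2$. Suppose that most of $\nu$ lies within a small distance $t$ of a plane. Sort the points into sectors of angle $t$ around a fixed point $w$. By the pigeonhole principle, pairs $(a,b)$ for which $w,a,b$ are collinear up to an error $t$ have measure $\gtrsim t$. This is the elementary bound in Heilbronn's triangle problem, and it needs no lower bound on the density.

If the right side of the theorem is much smaller than $t$, most of these thin triangles are nearly horizontal. Take two of them, $(w,a,b)$ and $(w,a',b')$. The lines $\aff{a,b}$ and $\aff{a',b'}$ then pass each other at a distance much smaller than $t$. So $a,b,a',b'$ are coplanar to much better accuracy than $t$. Since $w$ is almost determined by these four points, such quadruples have measure $\gtrsim1$. Thus a definite part of $\nu$ is much flatter than we assumed. A second use of thin triangles spreads this flatness to all of $\nu$.

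In this section the points $w,a,b$ and the entries of the tuples $y,z$ belong to $\spt\nu$, and all constants may depend on $\Lambda$. We put
\[
E:=\int\dist(0,\aff{y_0,\dots,y_m})^p\,d\nu^{m+1}.
\]
Estimates \eqref{tube} and \eqref{product} and Lemma~\ref{degenerate} hold for $\nu$. Given a plane $P$, we write $v^\perp$ for the component of a vector $v$ normal to $P$.

\subsection{Tilted planes and good tuples}

\begin{lemma}[Tilt]\label{tilt}
Let $y\in U_t(P)^m$ with $V(0,y)\ge\gamma$. Put $L:=\aff y$ and $v:=w-\pi_Lw$. Then
\[
|v^\perp|\le C(\gamma)\,|v|\,\bigl(\dist(0,\aff{w,y})+\dist(0,P)+t\bigr).
\]
\end{lemma}

\begin{proof}
Let $v\ne0$, $e:=v/|v|$ and $x_0:=\pi_L0$. We have $|x_0|\gtrsim\gamma$ and $V(y)\gtrsim\gamma$, so $\dist(x_0,P)\lesssim t$ by (F). The point of $\aff{w,y}$ nearest to $0$ has the form $x=x_0+\alpha e$, with $\alpha^2+|x|^2=|x_0|^2$. Therefore
\[
|\alpha|\,|e^\perp|\le\dist(x,P)+\dist(x_0,P)\le|x|+\dist(0,P)+Ct .
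\]
If $|x|\le|x_0|/2$, then $|\alpha|\gtrsim\gamma$ and we are done. Otherwise $|e^\perp|\le1\le C(\gamma)|x|$.
\end{proof}

\begin{lemma}[Good tuples]\label{good}
For every $\eta>0$ there are $\gamma,\sigma_0>0$ with the following property. Let $P$ be a plane, $0<\sigma\le\sigma_0$, $A\subset U_\sigma(P)$ a Borel set, and $w\in U_\sigma(P)$. For $y\in A^{m-1}$ put
\[
N(w,y):=\{b\in A:\ \dist(b,\aff{w,y})\le\sigma/\gamma,\ \dist(b,\aff y)\ge\gamma\}.
\]
Call $(w,y)$ \emph{good} if $V(0,w,y)\ge\gamma$ and $\nu(N(w,y))\ge\gamma\sigma$. Then the tuples $y\in A^{m-1}$ for which $(w,y)$ is not good have measure at most $\eta$.
\end{lemma}

\begin{proof}
By \eqref{tube} and \eqref{product} we can fix $\gamma_1>0$ such that the $y$ with $V(0,w,y)<\gamma_1$ have measure at most $\eta/2$. We discard them. The constants $C_1,c_1$ below may depend on $\gamma_1$ and $\eta$. Write $y=(z,a)$ with $z\in A^{m-2}$; for $m=2$ the tuple $z$ is empty. For the remaining $y$ we have $V(w,z)\gtrsim\gamma_1$ and $\dist(a,\aff{w,z})\gtrsim\gamma_1$.

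Fix $z$, and let $\Pi$ be the orthogonal projection whose kernel is spanned by the vectors $z_j-w$. These $m-2$ vectors lie within $2\sigma$ of the direction space of $P$. For small $\sigma$, their projections onto that space can be completed to a basis by two orthonormal vectors $e_1,e_2$ perpendicular to them. Every $a\in A$ then satisfies
\[
a-w=\sum_j\alpha_j(z_j-w)+\alpha'e_1+\alpha''e_2+O(C_1\sigma).
\]
So $\Pi(a-w)$ lies within $C_1\sigma$ of a fixed two-dimensional subspace. For the remaining $a$, its direction lies within $C_1\sigma$ of a fixed great circle. We may therefore partition these $a$ into at most $C_1/\sigma$ \emph{sectors} such that
\[
\dist(b,\aff{w,z,a})\le C_1\sigma\qquad\text{whenever $a$ and $b$ belong to the same sector.}
\]
Discard all $y=(z,a)$ for which the sector of $a$ has measure less than $c_1\sigma$. If $c_1$ is small, they have total measure at most $\eta/2$.

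Let $y=(z,a)$ be one of the tuples that are left. Consider the points $b$ in the sector of $a$ with $\dist(b,\aff y)<\gamma$. They lie within $C_1\sigma$ of the $(m-1)$-plane $\aff{w,y}$, and within $\gamma$ of its $(m-2)$-dimensional subplane $\aff y$. So they are covered by $C(1+\gamma/\sigma)\sigma^{2-m}$ balls of radius $C_1\sigma$, and their measure is at most $C_1(\sigma+\gamma)\sigma$. For small $\gamma$ and $\sigma_0$ this is at most $c_1\sigma/2$. The rest of the sector lies in $N(w,y)$ once $\gamma\le1/C_1$. Taking also $\gamma\le\min(\gamma_1,c_1/2)$, we see that $(w,y)$ is good.
\end{proof}

Let $(w,y)$ be good and $b\in N(w,y)$. We may assume $\sigma_0\le\gamma^2/2$. Then the projection of $b$ onto $\aff{w,y}$ has distance at least $\gamma/2$ from $\aff y$. So its barycentric coordinate with respect to $w$ has modulus $\gtrsim\gamma$. We can therefore exchange $w$ and $b$: with constants depending on $\gamma$,
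\begin{equation}\label{exchange}
\dist(w,\aff{y,b})\le C\sigma,\qquad V(b,y,x)\ge c\,V(w,y,x)-C\sigma\quad\text{for all }x\in B(0,\Lambda).
\end{equation}
After decreasing $\sigma_0$, this gives in particular $V(0,y,b)\ge c$.

\subsection{Improving flatness}

Let $\beta:=\min_P\int\dist(y,P)\,d\nu$. Since $\beta\lesssim1$, we may assume that $E$ is smaller than any given constant.

\step{Step 1 (rough bounds).}
By Lemma~\ref{degenerate} and Chebyshev's inequality there is an $m$-tuple $y$ with $V(0,y)\ge c$ and $\int\dist(0,\aff{w,y})^p\,d\nu(w)\lesssim E$. Computing $V(0,w,y)$ in two ways, we get $\dist(w,\aff{0,y})\lesssim\dist(0,\aff{w,y})$. Hence
\begin{equation}\label{rough}
\beta\lesssim E^{1/p}.
\end{equation}
Next, suppose that $\nu(U_t(P))\ge\tau$. Then there is $y\in U_t(P)^{m+1}$ with $V(y)\ge c(\tau)$ and $\dist(0,\aff y)^p\le C(\tau)E$. By (F),
\begin{equation}\label{origin}
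\dist(0,P)\le C(\tau)(t+E^{1/p}).
\end{equation}

\step{Step 2 (from a part of $\nu$ to all of it).}
\emph{If $\nu(U_t(P))\ge\tau$, and if $t>0$ and $E$ are small in terms of $\tau$, then}
\begin{equation}\label{boost}
\int\dist(w,P)\,d\nu(w)\le C(\tau)(t+E).
\end{equation}
In this step all constants depend on $\tau$. Let $A:=U_t(P)$, and let $w$ be a point with $\sigma:=\dist(w,P)\ge t$. We claim that the set
\[
Y(w):=\{y\in A^m:\ V(0,y)\ge c,\ \dist(w,\aff y)\le C\sigma\}
\]
has measure at least $c\sigma$. Let $\sigma_0$ be given by Lemma~\ref{good} for $\eta=\tau^{m-1}/2$. If $\sigma\le\sigma_0$, the claim follows from that lemma and \eqref{exchange}. If $\sigma>\sigma_0$, the second condition in $Y(w)$ is void for large $C$, and the claim follows from Lemma~\ref{degenerate}.

For $y\in Y(w)$, the vector $v:=w-\pi_{\aff y}w$ satisfies $|v|\le C\sigma$. By (F) it also satisfies $|v^\perp|\ge\sigma-Ct$. Fix $C_2$ such that $|v^\perp|\ge\sigma/2$ whenever $\sigma\ge C_2t$. For such $w$, Lemma~\ref{tilt} and \eqref{origin} give
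\[
\dist(0,\aff{w,y})\ge c-C(t+E^{1/p})\ge c/2 .
\]
Integrating over $y\in Y(w)$ and then over $w$, we get
\[
E\gtrsim\int_{\{\dist(w,P)\ge C_2t\}}\dist(w,P)\,d\nu(w).
\]
This proves \eqref{boost}.

\step{Step 3 (a flatter part).}
\emph{There is $\tau_0=\tau_0(m,n,p,\Lambda)>0$ with the following property. If $\nu(U_t(P))\ge1/(2\Lambda)$ and $t>0$ is small, then some plane $P'$ satisfies}
\begin{equation}\label{flatter}
\nu(U_{t'}(P'))\ge\tau_0,\qquad t':=Ct\bigl((E/t)^{1/p}+t\bigr).
\end{equation}
Let $A:=U_t(P)$, and apply Lemma~\ref{good} with $\sigma=t$ and a small constant $\eta$. Consider the tuples $(w,z,a,a')\in A^{m+1}$, with $z\in A^{m-2}$, such that $(w,z,a)$ and $(w,z,a')$ are good and $V(w,z,a,a')\ge c$. By Lemmas~\ref{good} and~\ref{degenerate} they have measure at least $c$. Adjoin $b\in N(w,z,a)$ and $b'\in N(w,z,a')$. We obtain a set of \emph{configurations} $(w,z,a,a',b,b')$ of measure at least $ct^2$.

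Discard the configurations with $\dist(0,\aff{w,z,a,b})>\theta$ or $\dist(0,\aff{w,z,a',b'})>\theta$. When the other points are fixed, $b'$ ranges over a set of measure $\lesssim t$, by \eqref{tube}. The same is true of $b$. So the discarded set has measure $\lesssim tE/\theta^p$. With $\theta:=C(E/t)^{1/p}$, the remaining configurations still have measure at least $ct^2$.

Fix one of them. Apply Lemma~\ref{tilt} to $L=\aff{w,z,a}$ and $v=b-\pi_Lb$. We have $|v|\lesssim t$. By \eqref{origin}, and since $E^{1/p}\le\theta$,
\[
|v^\perp|\lesssim t(\theta+t).
\]
The plane $Q:=\aff{w,z,a,a'}$ contains $L$, and $\angle(Q,P)\lesssim t$ by (F). Hence $\dist(b,Q)\lesssim t(\theta+t)$. The same holds for $b'$. By \eqref{Vflat}, $V(z,a,a',b,b')\lesssim t(\theta+t)$. Together with \eqref{exchange} for $x=a'$, this yields
\begin{equation}\label{D}
V(z,a,a',b)\ge c,\qquad\dist(b',\aff{z,a,a',b})\le Ct(\theta+t).
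\end{equation}

Next we show that the other points of a configuration confine $w$ to a set of measure $\lesssim t^2$. By \eqref{exchange}, $w$ lies within $Ct$ of both $(m-1)$-planes
\[
L_1:=\aff{z,a,b},\qquad L_2:=\aff{z,a',b'}.
\]
By \eqref{D}, $\dist(a',L_1)\ge c$. Choose a $1$-Lipschitz affine function $\xi$, depending only on $(z,a,a',b)$, that vanishes on $L_1$ and has $\xi(a')\ge c$. Since $|\xi(\pi_{L_2}w)|\lesssim t$ and $a'\in L_2$, the gradient of $\xi|_{L_2}$ has length $\gtrsim1$. So $w$ lies within $Ct$ of the $(m-2)$-plane $L_2\cap\{\xi=0\}$, and \eqref{tube} gives the bound $Ct^2$.

By Fubini's theorem, the tuples $(z,a,a',b,b')$ satisfying \eqref{D} have measure at least $c$. For a suitable choice of $(z,a,a',b)$, the plane $P':=\aff{z,a,a',b}$ therefore satisfies \eqref{flatter}.

\step{Step 4 (conclusion).}
We may assume $\beta>0$. Let $P$ be optimal for $\beta$, and put $t:=2\Lambda\beta$. Then $\nu(U_t(P))\ge1/(2\Lambda)$. By \eqref{rough}, both $t$ and the number $t'$ in \eqref{flatter} are small when $E$ is small. Apply Step~3, and then Step~2 to $P'$ with $\tau=\tau_0$. We obtain
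\[
\beta\lesssim t'+E\lesssim E^{1/p}\beta^{1-1/p}+\beta^2+E .
\]
As $\beta$ is small, Young's inequality gives $\beta\lesssim E$. This proves Theorem~\ref{thin}.\qed

\section{Lipschitz graphs and rectifiability}\label{S5}

In this section $\omega$ is either $\omega_h$ or $\omega_\kappa$, and $p>1$ is arbitrary. The next result is the analogue of \cite[Proposition 1.2]{leger}. As in that paper, we stop when the density becomes small, and we count the stopping balls in a projection. Since we control the first power of $\beta$, no further stopping rule for angles is needed.

\begin{theorem}[Small energy]\label{graph}
For each $\lambda\in(0,1)$ there is $\eps>0$ with the following property. If $\mu$ is admissible, $\diam\spt\mu\le1$ and $\EE_{p,0}(\mu)\le\eps$, then there is a rotated graph $\Gamma$ of a $\lambda$-Lipschitz function on $\R^m$ with $\mu(\R^n\setminus\Gamma)\le\lambda$.
\end{theorem}

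\begin{proof}
Let $\delta\le\lambda$ be a small multiple of $\lambda$, to be fixed in Step~3. Put $\eta:=\lambda/100$ and $J:=J_{2^{-m}\delta,0}$. We may assume $\mu(\R^n)\ge\delta$. By Proposition~\ref{runs} we may also assume $\int J\,d\mu\le\zeta^2$, with $\zeta$ as small as we like. Put
\[
X_k:=\{x\in\spt\mu:\ J(x)\le\zeta,\ k_\delta(x)\ge k\}.
\]
Then $\mu(\R^n\setminus X_0)\le\zeta$. Let $P_*$ be an optimal plane for the whole measure $\mu$. Let $\pi$ and $\pi^\perp$ be the linear projections onto its direction space and onto the orthogonal complement. In Steps 1 and 2 the constants may depend on $\delta$ and $\lambda$.

\step{Step 1 (points far from the planes).}
Let $N_k$ be a maximal $r_k$-separated subset of $X_k$. For $a\in N_k$ let $P_a$ be an optimal plane for $B(a,2r_k)$, with $P_a=P_*$ if $k\le1$. Lemma~\ref{compare}(iii), applied to the successive balls $B(a,r_j)$, gives
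\[
\angle(P_a,P_*)\lesssim J(a)\le\zeta .
\]
The set $F_a:=\{y\in B(a,2r_k):\dist(y,P_a)>\eta r_k\}$ has measure $\lesssim\beta(a,2r_k)r_k^m$. If $x\in B(a,r_k)\cap\spt\mu$, then $B(x,r_j)\supset B(a,r_{j+1})$ for $j<k$. So $\beta(x,r_{\max(k-2,0)})$ is one of the terms of $J(x)$, and it is $\gtrsim\beta(a,2r_k)$. For fixed $k$ the balls $B(a,r_k)$ have bounded overlap and measure at least $\delta r_k^m$. Hence
\[
\sum_k\sum_{a\in N_k}\mu(F_a)\lesssim\int J\,d\mu\le\zeta^2 .
\]
Let $Z$ be $X_0$ with all the sets $F_a$ removed. For small $\zeta$ we have $\mu(\R^n\setminus Z)\le\lambda/2$.

\step{Step 2 (the cone condition).}
Let $x\in Z\cap X_k$ and $y\in Z$. Take the largest $j\le k$ with $|x-y|\le r_j$, and a point $a\in N_j$ with $|x-a|\le r_j$. Both $x$ and $y$ lie within $\eta r_j$ of $P_a$, and $r_j\le\max(2|x-y|,r_k)$. So for small $\zeta$
\begin{equation}\label{cone}
|\pi^\perp(x-y)|\le2\eta r_j+C\zeta|x-y|\le5\eta|x-y|+2\eta r_k .
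\end{equation}
Letting $k\to\infty$ and using Kirszbraun's theorem, we see that $Z\cap\bigcap_kX_k$ lies on a $\lambda$-Lipschitz graph $\Gamma$ over $P_*$.

\step{Step 3 (low density).}
Let $x\in Z\cap X_k\setminus X_{k+1}$, and put $\rho(x):=r_{k+1}$. Then $\mu(B(x,\rho(x)))<\delta\rho(x)^m$. By \eqref{cone}, every $y\in Z$ with $|\pi(x-y)|\le\rho(x)/2$ lies in $B(x,\rho(x))$.

Among the $m$-dimensional discs with centres $\pi x$ and radii $\rho(x)/10$, choose a disjoint family, indexed by points $x_i$, whose fivefold enlargements cover all the centres. These discs lie in a disc of radius $2$. Therefore
\[
\mu(Z\setminus\Gamma)\le\sum_i\delta\rho(x_i)^m\le C(m)\,\delta .
\]
We fix $\delta$ so that the right side is at most $\lambda/2$.
\end{proof}

\begin{theorem}[Rectifiability of measures]\label{measures}
Let $\mu$ be a finite Borel measure on $\R^n$. Suppose that for $\mu$-almost every $x$
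\[
0<\limsup_{r\to0}\frac{\mu(B(x,r))}{r^m}<\infty,\qquad\int\frac{\omega(x,y)^p}{\diam(x,y)^{q_0}}\,d\mu^{m+1}(y)<\infty .
\]
Then $\mu$ is carried by countably many $m$-dimensional Lipschitz graphs.
\end{theorem}

\begin{proof}
By the Lebesgue--Besicovitch density theorem, the hypotheses pass to restrictions of $\mu$. If the conclusion fails, we may therefore assume that $\mu\ne0$ and that $\mu$ vanishes on every Lipschitz graph. After restricting further and multiplying by a constant, we may also assume that $\mu$ is admissible and has upper density greater than some $\theta\in(0,1)$ almost everywhere.

Let $\eps$ be given by Theorem~\ref{graph} for $\lambda=2^{-m-1}\theta$. For small $\rho$ the set
\[
G:=\Bigl\{x:\int_{B(x,\rho)^{m+1}}\omega(x,y)^p\diam(x,y)^{-q_0}\,d\mu^{m+1}(y)\le\eps\Bigr\}
\]
has positive measure. So there is a ball $B$ of diameter $r<\rho$ with $\mu(G\cap B)\ge\theta(r/2)^m$. The restriction of $\mu$ to $G\cap B$ has energy $\EE_{p,0}\le\eps r^m$. After rescaling by $1/r$, Theorem~\ref{graph} gives a Lipschitz graph of positive measure. This is a contradiction.
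\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}]
The upper density of $\HH^m|_E$ is positive and finite almost everywhere on $E$ \cite[Theorem 6.2]{mattila}. Apply \eqref{special} and Theorem~\ref{measures}.
\end{proof}

\section{The energy spaces}

\subsection{Ahlfors regular measures: Proof of Theorem~\ref{T2}}

Multiplying $\mu$ by a constant, we may assume that it is admissible. For some $\delta>0$ we have $k_\delta=\infty$ on $\spt\mu$, and then $\JJ_s(\mu)\approx\int J_{\delta,s}\,d\mu$. So the upper bounds for $\JJ_s$ follow from Proposition~\ref{runs} and \eqref{special}. The first assertion of Theorem~\ref{onescale} and the reverse of \eqref{fubini} give $\EE_{p,s}\lesssim\JJ_s$, and in particular $\RR_{q_0+s}\lesssim\JJ_s$.

It remains to bound $\LL$, whose denominator is more singular. Fix $x\in\spt\mu$, say $x=0$, and write $\beta_l:=\beta(0,r_l)$. We show that
\begin{equation}\label{Lpoint}
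\int\frac{h(0,y)^{m+1}}{\prod_i|y_i|^{m+1}}\,d\mu^{m+1}(y)\lesssim\sum_{l\ge0}\beta_l .
\end{equation}
Let $P_l$ be optimal for $\beta_l$. By Lemma~\ref{compare}(iii),
\[
\angle(P_l,P_{l+1})\lesssim\beta_l+\beta_{l+1},\qquad\dist(0,P_l)\le\dist(0,P_{l+1})+Cr_l(\beta_l+\beta_{l+1}).
\]
Also $\dist(0,P_l)\lesssim r_l\to0$. Hence the translate $P_k'$ of $P_k$ through $0$ satisfies
\begin{equation}\label{centred}
\frac1{r_j^{m+1}}\int_{B(0,r_j)}\dist(y,P_k')\,d\mu\lesssim\sum_{l\ge k}\min(1,2^{j-l})\,\beta_l\qquad\text{for }j\ge k .
\end{equation}

By symmetry it suffices to integrate in \eqref{Lpoint} over the shells $\rho_i/2<|y_i|\le\rho_i$, where $\rho_i=r_{j_i}$ and $j_0\ge\dots\ge j_m=:k$. Let $\mathbb E$ denote integration with respect to the product of the measures $\rho_i^{-m}\mu$ on these shells. The shells contribute at most a constant times
\[
\prod_{i=1}^m\frac{\rho_0}{\rho_i}\cdot\mathbb E\,(h/\rho_0)^{m+1}.
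\]
We have $h\le\rho_0$ and $h=V(0,y)/V(y)$. So \eqref{wedge} gives
\[
\frac h{\rho_0}\lesssim\sum_i\min\Bigl(1,\frac{\alpha_i}\xi\Bigr),\qquad\alpha_i:=\frac{\dist(y_i,P_k')}{\rho_i},\qquad\xi:=\frac{V(y)}{\rho_1\cdots\rho_m}.
\]
The product rule \eqref{product} applies to $\xi$ when any one of the $y_i$ is fixed. For $i=0$, choose $y_1,\dots,y_m$ in turn and use \eqref{tube}. For $i\ge1$, choose $y_0$ first, with the factor $\xi_1=|y_0-y_i|/\rho_i$, and then the other points. Here either $\rho_i\ge4\rho_0$ and $\xi_1\ge1/4$, or else $\rho_i\approx\rho_0$. In both cases the $y_0$ with $\xi_1\le\tau$ have normalized measure $\lesssim\tau^m$. Together with \eqref{centred}, this gives
\[
\mathbb E\,(h/\rho_0)^{m+1}\lesssim\sum_i\mathbb E\,\alpha_i\lesssim\sum_{l\ge k}\min(1,2^{j_0-l})\,\beta_l .
\]
The sum of the weights $\prod_i\rho_0/\rho_i$ over $j_1,\dots,j_{m-1}$ is $\lesssim2^{k-j_0}$. Summing next over $j_0\ge k$ and over $k$, we bound the left side of \eqref{Lpoint} by
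\[
C\sum_{k\ge0}\sum_{l\ge k}(1+l-k)\,2^{k-l}\beta_l\lesssim\sum_l\beta_l .
\]
Integration in $x$ completes the proof.\qed

\subsection{Graphs of Besov class}

For $f:\R^m\to\R^{n-m}$ put $\Phi(u):=(u,f(u))$ and
\[
\Omega_f(u,r):=\inf_{A\text{ affine}}r^{-m-1}\int_{B(u,r)}|f-A| .
\]
We use the description of Besov spaces by local oscillations \cite{dorronsoro}, \cite[Section 3.5]{triebel}. For $0\le s<1$, a function $f\in L^1$ belongs to $B^{1+s}_{1,1}$ if and only if
\begin{equation}\label{osc}
\int_{\R^m}\int_0^1\frac{\Omega_f(u,r)}{r^s}\,\frac{dr}r\,du<\infty .
\end{equation}
The corresponding local statement follows by means of cut-off functions.

Let $f$ be Lipschitz and $F_0\subset\R^m$ compact. Let $\mu$ be the image under $\Phi$ of Lebesgue measure on $F_0$, multiplied by a constant to make it admissible. It is comparable to $\HH^m$ on $\Phi(F_0)$. Fix a power of two $L\ge\operatorname{Lip}\Phi$. In this subsection the constants may depend on $L$. Clearly
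\begin{equation}\label{betaOmega}
\beta(\Phi(u),r)\lesssim\Omega_f(u,r).
\end{equation}
Conversely, if $|F_0\cap B(u,r)|\ge\delta r^m$, then there is an affine map $A$ with
\begin{equation}\label{Omegabeta}
|DA|\lesssim1,\qquad\int_{F_0\cap B(u,r)}|f-A|\lesssim\beta(\Phi(u),Lr)\,r^{m+1}.
\end{equation}
To see this, let $P$ be optimal for $\beta(\Phi(u),Lr)$. Choose $u_0,\dots,u_m\in F_0\cap B(u,r)$ with $V(u_0,\dots,u_m)\gtrsim r^m$ and $\dist(\Phi(u_i),P)\lesssim r\beta(\Phi(u),Lr)$. Let $A$ interpolate $f$ at these points, and apply (F) to $P$ and the graph of $A$.

\begin{proof}[Proof of Theorem~\ref{T5}(i) and (ii)]
The measure $\HH^m|_\Sigma$ is Ahlfors regular. The simplices of diameter at most $r$ therefore have measure $\lesssim r^{q_0}$, and (i) follows from $\kappa\le2/\diam T$. For (ii) put $s=q-q_0$. By Theorem~\ref{T2}, the energy is finite if and only if $\JJ_s$ is finite. By \eqref{betaOmega} and \eqref{Omegabeta}, this is the local form of \eqref{osc} in every graph patch.
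\end{proof}

For sets with holes we use a construction of Whitney type.

\begin{lemma}[Extension]\label{extension}
Let $f$, $F_0$ and $\mu$ be as above, and suppose that $\EE_{p,s}(\mu)<\infty$ for some $p>1$, $0\le s<1$ and $\omega\in\{\omega_h,\omega_\kappa\}$. Then almost all of $F_0$ is covered by countably many compact sets, on each of which $f$ agrees with a function in $C^1\cap B^{1+s}_{1,1}$.
\end{lemma}

\begin{proof}
We may assume $\diam\Phi(F_0)\le1$. By Lebesgue's density theorem, almost every $u\in F_0$ has $k_\delta(\Phi(u))=\infty$ for some $\delta>0$. For each $\delta$, the function $J:=J_{2^{-m}\delta,s}$ is $\mu$-integrable by Proposition~\ref{runs}. By Egorov's theorem it therefore suffices to treat a compact set $F\subset F_0$ such that $k_\delta=\infty$ on $\Phi(F)$ and the series defining $J$ converges uniformly on $\Phi(F)$.

Choose $k_0$ with $8Lr_{k_0}\le1$. For $k\ge k_0$ let $N_k$ be a maximal $r_k$-separated subset of $F$. Choose smooth functions $\theta_a\ge0$, $a\in N_k$, supported in $B(a,2r_k)$, with $\sum_{a\in N_k}\theta_a=1$ on $F$ and $|D^j\theta_a|\lesssim r_k^{-j}$ for $j\le2$. Let $A_a$ be given by \eqref{Omegabeta} for the ball $B(a,4r_k)$, and put $\beta_a:=\beta(\Phi(a),4Lr_k)$. Define
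\[
g:=\sum_{a\in N_{k_0}}\theta_aA_a+\sum_{k\ge k_0}\ \sum_{a\in N_k,\ b\in N_{k+1}}\psi_{ab},\qquad\psi_{ab}:=\theta_a\theta_b\,(A_b-A_a).
\]
On $F$ the partial sums equal $\sum_{a\in N_k}\theta_aA_a$, which differs from $f$ by $O(r_k)$. So $g=f$ on $F$.

If $\psi_{ab}\ne0$, then $A_a$ and $A_b$ both approximate $f$ in $L^1$ on $F_0\cap B(b,r_{k+1})$, a set of measure $\gtrsim r_k^m$. Hence
\[
|D^j\psi_{ab}|\lesssim(\beta_a+\beta_b)\,r_k^{1-j}\qquad\text{for }j=0,1,2 .
\]
Let $u\in\R^m$, and let $u'$ be a nearest point of $F$. If $\theta_a(u)\neq0$, then $|a-u'|\le4r_k$, and so $\beta_a\lesssim\beta(\Phi(u'),8Lr_k)$. Thus the series for $g$ converges in $C^1$, and $g$ has compact support.

Splitting the integral \eqref{besov} at $|h|=r_k$ and using $s<1$, we get $[\psi_{ab}]_s\lesssim(\beta_a+\beta_b)r_k^{m-s}$. For $x\in B(\Phi(a),r_k)\cap\spt\mu$ we have $\beta_a\lesssim\beta(x,8Lr_k)$, and this scale occurs in $J(x)$. For fixed $k$ these balls have bounded overlap and measure at least $\delta r_k^m$. Therefore
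\[
\sum_{a,b}[\psi_{ab}]_s\lesssim\sum_k\sum_{a\in N_k}\beta_a\,r_k^{m-s}\lesssim\int J\,d\mu<\infty .
\]
The first sum in the definition of $g$ is smooth and compactly supported. So $g\in B^{1+s}_{1,1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T3}]
Assume (i), or its version for $\LL$. We may take the pieces to be bounded, and then $\EE_{p,0}$ is finite on them as well, for the $p$ given by \eqref{special}. By Theorem~\ref{measures}, almost all of $E$ is a countable union of compact subsets of Lipschitz graphs, each of finite energy. Lemma~\ref{extension} gives (ii).

Conversely, the graph of a function in $C^1\cap B^{1+s}_{1,1}$ over a cube is Ahlfors regular. By \eqref{osc} and \eqref{betaOmega} it has $\JJ_s<\infty$. By Theorem~\ref{T2} it has finite energy. So have its Borel subsets, and so have all sets of measure zero.
\end{proof}

\section{Rigidity for large exponents}

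We prove Theorem~\ref{T5}(iii). A round sphere has finite energy for every $q$. Conversely, let $q\ge q_0+1$ and $\RR_q(\Sigma)<\infty$. Two spheres that share a relatively open set coincide. Since $\Sigma$ is compact, connected and without boundary, it suffices to show that every graph patch lies in a sphere.

Let the patch be $\Phi(Q)$, where $Q$ is a closed cube and $\Phi(u)=(u,f(u))$. We may assume that it has diameter $1$. Let $\mu$ be the image of Lebesgue measure on $Q$, normalized to be admissible. Then $\EE^\kappa_{q,1}(\mu)\le\RR_q(\mu)<\infty$. Constants may now depend on the patch.

\step{Step 1 ($f\in W^{2,1}_{\rm loc}$).}
We use $I^\kappa$ with $p=q$. By \eqref{fubini}, the function
\[
M(u):=1+\sum_{k\ge0}I^\kappa(\Phi(u),r_k)/r_k
\]
is integrable on $Q$. By \eqref{kapparec}, the spheres $S_k$ at $\Phi(u)$ satisfy $\kappa(S_k)\lesssim M(u)$, and $\beta(\Phi(u),r_k)\lesssim r_kM(u)$. By \eqref{Omegabeta}, $\Omega_f(u,r)\lesssim rM(u)$ for interior points $u$ and small $r$.

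Let $f_r$ be the mollification of $f$ at scale $r$. Subtracting an affine function from $f$ does not change $D^2f_r$. Hence
\[
|D^2f_r(u)|\lesssim\Omega_f(u,r)/r\lesssim M(u).
\]
Letting $r\to0$, we find that $f\in W^{2,1}_{\rm loc}$.

\step{Step 2 (umbilicity).}
Let $P(u)$ be the matrix of the orthogonal projection onto the range of $D\Phi(u)$. We claim that for almost every $u$ there is a vector $H(u)\in\R^n$ with
\begin{equation}\label{umbilic}
(\mathrm{Id}-P)\,D^2\Phi(h,h)=|D\Phi\,h|^2\,H\qquad\text{for all }h\in\R^m .
\end{equation}
At almost every $u$ we have $M(u)<\infty$, and $\Phi$ has a second order Taylor expansion whose error has mean $o(r^2)$ over $|h|\le r$ \cite[Theorem 3.4.2]{ziemer}. Fix such a point. Since $I^\kappa(\Phi(u),r_k)=o(r_k)$, the mean of $\dist(\Phi(u+h),S_k)$ over $|h|\le r_k/L$ is $o(r_k^2)$.

Choose $o_k\in S_k$ with $|o_k-\Phi(u)|\lesssim r_k$. Let $\Pi_k$ be the projection onto the normal space of $S_k$ at $o_k$, and let $H_k$ be the curvature vector of $S_k$ there. The vectors $H_k$ are bounded. The map
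\[
G_k(y):=\Pi_k(y-o_k)-\tfrac12|y-o_k|^2H_k
\]
vanishes on $S_k$ and is Lipschitz near $o_k$, uniformly in $k$. So $|G_k(\Phi(u+h))|$ has mean $o(r_k^2)$.

Insert the Taylor expansion. Up to an error of mean $o(r_k^2)$, we obtain a quadratic polynomial in $h$. Its linear part is $\Pi_kD\Phi\,h+O(r_k|h|)$, and its quadratic part is
\[
\tfrac12\bigl(\Pi_kD^2\Phi(h,h)-|D\Phi\,h|^2H_k\bigr).
\]
All norms on quadratic polynomials are equivalent, so the coefficients of both parts tend to zero. The first gives $\Pi_k\to\mathrm{Id}-P(u)$. The second then gives \eqref{umbilic}.

\step{Step 3 (integration).}
The vector field $H$ is locally integrable, and $PH=0$. Since $P$ is a smooth function of $Df$, the chain rule and \eqref{umbilic} give
\begin{equation}\label{dP}
\partial_iP=H\otimes\partial_i\Phi+\partial_i\Phi\otimes H .
\end{equation}
For indices $a,b\le m$ this reads $\partial_iP_{ab}=H_a\delta_{ib}+\delta_{ia}H_b$. Taking $a=b$, we see that $P_{aa}$, and hence $H_a$, depends only on $u_a$. Taking $a\ne b$, we get $\partial_aH_a=\partial_a\partial_bP_{ab}=\partial_bH_b$ in the sense of distributions. Since $m\ge2$, it follows that $H_a=\lambda u_a+d_a$ with constants $\lambda$ and $d_a$.

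For $a\le m<\alpha$, equation \eqref{dP} now gives
\[
\partial_i(P_{a\alpha}-H_a\Phi_\alpha)=\delta_{ia}(H_\alpha-\lambda\Phi_\alpha).
\]
So $H_\alpha-\lambda\Phi_\alpha$ depends only on $u_a$, for each $a\le m$, and is therefore constant. Thus $H=\lambda\Phi+d$ with $d\in\R^n$. Differentiating $PH=0$ yields $|H|^2=-\lambda$.

If $\lambda=0$, then $H=0$ and $P$ is constant, so the patch lies in a plane. Otherwise translate so that $d=0$. Then $|\Phi|^2=-1/\lambda$. By \eqref{dP}, the matrix $P+\Phi\otimes\Phi/|\Phi|^2$ is constant. It is an orthogonal projection of rank $m+1$ that fixes $\Phi$. So the patch lies in a round $m$-sphere.\qed

\appendix

\section{A rectifiable set without subsets of finite energy}

We prove Corollary~\ref{C4}. Let $e\in\R^{n-m}$ be a unit vector, $\lambda_k:=2^{k^2}$, and
\[
f(u):=\sum_{k\ge1}\frac{\cos(\lambda_ku_1)}{k\lambda_k}\,e .
\]
Since $\sum k^{-2}<\infty$, this is an absolutely continuous function of $u_1$. It therefore agrees with a $C^1$-function on a compact set $F_0\subset\R^m$ of positive measure. Let $E$ be the graph of $f$ over $F_0$.

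Suppose that a subset of $E$ of positive measure has finite energy. By \eqref{special} and Lemma~\ref{extension}, $f$ agrees with some $g\in B^1_{1,1}$ on a compact set $F$ with $|F|>0$.

Let $\frac12\le\lambda_k|h|\le1$ and $|h_1|\ge|h|/2$. In the second difference of $f$, the terms with index below $k$ contribute $O(\lambda_{k-1}\lambda_k^{-2})$, and those with index above $k$ contribute $O(\lambda_{k+1}^{-1})$. Hence
\[
|f(u+h)+f(u-h)-2f(u)|\ge\frac{c\,|\cos(\lambda_ku_1)|-o(1)}{k\lambda_k}\qquad\text{as }k\to\infty .
\]
On $F_h:=F\cap(F+h)\cap(F-h)$ we may replace $f$ by $g$. We have $|F\setminus F_h|\to0$ as $h\to0$, and $\int_F|\cos(\lambda_ku_1)|\,du\to2|F|/\pi$. So for large $k$ these vectors $h$ contribute at least $c|F|/k$ to $[g]_0$. The sum over $k$ diverges, which contradicts $g\in B^1_{1,1}$.\qed

\begin{thebibliography}{99}
\footnotesize

\bibitem{AT} Azzam, J.; Tolsa, X. Characterization of $n$-rectifiability in terms of Jones' square function: Part II. \emph{Geom. Funct. Anal.} \textbf{25} (2015), 1371--1412.

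\bibitem{BK} Blatt, S.; Kolasi\'nski, S. Sharp boundedness and regularizing effects of the integral Menger curvature for submanifolds. \emph{Adv. Math.} \textbf{230} (2012), 839--852.

\bibitem{DS} David, G.; Semmes, S. \emph{Analysis of and on uniformly rectifiable sets.} Math. Surveys Monogr. 38, AMS, Providence, 1993.

\bibitem{dorronsoro} Dorronsoro, J.R. Mean oscillation and Besov spaces. \emph{Canad. Math. Bull.} \textbf{28} (1985), 474--480.

\bibitem{kol1} Kolasi\'nski, S. Integral Menger curvature for sets of arbitrary dimension and codimension. arXiv:1011.2008.

\bibitem{kol2} Kolasi\'nski, S. Higher order rectifiability of measures via averaged discrete curvatures. \emph{Rev. Mat. Iberoam.} \textbf{33} (2017), 861--884.

\bibitem{leger} L\'eger, J.C. Menger curvature and rectifiability. \emph{Ann. of Math.} (2) \textbf{149} (1999), 831--869.

\bibitem{LW1} Lerman, G.; Whitehouse, J.T. High-dimensional Menger-type curvatures. Part I: Geometric multipoles and multiscale inequalities. \emph{Rev. Mat. Iberoam.} \textbf{27} (2011), 493--555.

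\bibitem{LW2} Lerman, G.; Whitehouse, J.T. High-dimensional Menger-type curvatures. Part II: $d$-separation and a menagerie of curvatures. \emph{Constr. Approx.} \textbf{30} (2009), 325--360.

\bibitem{mattila} Mattila, P. \emph{Geometry of sets and measures in Euclidean spaces.} Cambridge University Press, 1995.

\bibitem{meurer} Meurer, M. Integral Menger curvature and rectifiability of $n$-dimensional Borel sets in Euclidean $N$-space. \emph{Trans. Amer. Math. Soc.} \textbf{370} (2018), 1185--1250.

\bibitem{SvdM} Strzelecki, P.; von der Mosel, H. Integral Menger curvature for surfaces. \emph{Adv. Math.} \textbf{226} (2011), 2233--2304.

\bibitem{tolsa} Tolsa, X. Characterization of $n$-rectifiability in terms of Jones' square function: Part I. \emph{Calc. Var. Partial Differential Equations} \textbf{54} (2015), 3643--3665.

\bibitem{triebel} Triebel, H. \emph{Theory of function spaces II.} Birkh\"auser, Basel, 1992.

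\bibitem{ziemer} Ziemer, W.P. \emph{Weakly differentiable functions.} Graduate Texts in Mathematics 120, Springer, New York, 1989.

\end{thebibliography}
\end{document}
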